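\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}

\title{Heat-bath exchange mixing via convex comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat-bath exchange dynamics, or binary collision process, for $N$ independent real variables with a common logconcave law, conditioned on their sum. We show that on every weighted graph or hypergraph, its spectral gap lies between $\lambda/3$ and $\lambda$, where $\lambda$ is the spectral gap of a single random walk. The constant does not depend on the law, on the conserved sum or on the graph. For the complete graph, this answers a question of Caputo~\cite{Cap08}. On graphs we also bound the mixing time by $O(\lambda^{-1}\log N)$ for starting points of polynomial size, which is the right order on every vertex-transitive graph. The proof rests on a sharp form of Efron's monotonicity theorem. It implies that the difference of two coupled copies of the process is dominated, in the convex order, by a linear process, namely the Kipnis--Marchioro--Presutti model.
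\end{abstract}

\section{Introduction}

Many stochastic models in kinetic theory and statistical mechanics describe particles that trade a conserved quantity through random collisions. Examples include Kac's model of a gas~\cite{Kac56} and the Kipnis--Marchioro--Presutti (KMP) model of heat conduction~\cite{KMP82}. The same chains serve as Gibbs samplers for distributions with a linear constraint. A basic problem is to bound their spectral gap with the correct dependence on the size and shape of the system, uniformly in the value of the conserved quantity.

The \emph{heat-bath exchange dynamics} is defined as follows. Each vertex $i$ of a graph carries a real number $x_i$. The equilibrium measure is proportional to $\prod_i e^{-V(x_i)}$ on a hyperplane $\sum_i x_i=s$. When the clock of an edge $\{i,j\}$ rings, the pair $(x_i,x_j)$ is redrawn from its conditional law given $x_i+x_j$. If $e^{-V}$ is the exponential density, the sum is split uniformly, and we recover the KMP model.

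For Gaussian and gamma laws, the process preserves the polynomials of any given degree, which allows explicit computations. For a general convex $V$ this structure is lost, and the shape of the collision law changes with the sum. Caputo~\cite{Cap08} raised the question of whether convexity of $V$ is enough for a uniform spectral gap on the complete graph. We show that it is, and that the answer extends to every geometry.

\begin{theorem}[main theorem, informal]
For every convex potential, every value of the conserved sum and every weighted graph or hypergraph, the heat-bath exchange dynamics satisfies
\[
\frac{\lambda}{3}\le\gap\le\lambda,
\]
where $\lambda$ is the spectral gap of the random walk driven by the same clocks.
\end{theorem}

The precise version is Theorem~\ref{thm:gap} below. We comment on two aspects of it.

First, the theorem says that linear test functions determine the spectral gap up to a factor $3$. This resembles both Aldous' spectral gap conjecture, proved in~\cite{CLR10}, and the Kannan--Lov\'asz--Simonovits (KLS) conjecture~\cite{KLS95}, which was recently proved as well (see~\cite{BKL26}). The KLS theorem concerns Dirichlet forms built from gradients. A one-dimensional Poincar\'e inequality bounds the heat-bath form from above by a weighted form of that kind, whereas a spectral gap needs a bound from below. We do not use either theorem.

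Second, the proof identifies an extremal model. We run two copies of the dynamics with the same randomness, and show that their difference is smaller in the convex order than it would be for the exponential law. In the exponential case the difference evolves by a product of independent random matrices, whose decay is easy to estimate. The comparison needs no smoothness, strict convexity or local limit theorem. It holds from every starting point, and so it also gives a mixing time bound (Theorem~\ref{thm:mix}).

\paragraph{Remark.} We do not determine the best constant in the lower bound. The exponential law on the complete graph shows that it is at most $2/3$. Our argument uses that the variables are real and identically distributed. It does not cover site-dependent potentials, laws on the integers, or vector-valued variables.

\subsection{Related work}

The order of the spectral gap of Kac's model was found by Janvresse~\cite{Jan01}, and its exact value by Carlen, Carvalho and Loss~\cite{CCL03} and by Maslen~\cite{Mas03}. The gap for the exponential law on the complete graph was computed by Giroux and Ferland~\cite{GF08}. Caputo~\cite{Cap08} gave a common treatment of these models by a reduction to systems with few particles, and Sasada~\cite{Sas13} transferred such estimates to lattices. For the diffusions with the same equilibrium measures, uniform gaps under various assumptions on $V$ were obtained in~\cite{Cap03,BW09,BM13}.

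Two earlier results are closest to ours. Caputo, Labb\'e and Lacoin~\cite{CLL22} treat a broad class of convex potentials on the \emph{path}. They show that the gap equals $\lambda$ and prove cutoff. Their argument uses a partial order on the partial sums $x_1+\dots+x_i$, which is special to the path. Kim, Quattropani and Sau~\cite{KQS25} treat \emph{arbitrary graphs} for the KMP model and other exchange models in which the updates are linear maps drawn independently of the configuration. They compare the gap with $\lambda$ through the decay of variance in a dual averaging process. To our knowledge, no comparison with $\lambda$ up to a universal constant was known for general convex potentials, even on the complete graph.

Several of our tools come from earlier work. Lemma~\ref{lem:decay} is the variance computation of~\cite{KQS25}, which in turn extends that of Aldous and Lanoue~\cite{AL12} for the averaging process. Deducing a gap from a coupling is a classical method of Chen and Wang~\cite{CW94}. The last stage of the coupling for the mixing time follows Smith~\cite{Smi13,Smi14}, who treated the uniform measure on the simplex. The new ingredients are Lemma~\ref{lem:quantile}, which sharpens a theorem of Efron~\cite{Efr65} for identically distributed variables, and the convex comparison that it yields.

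\subsection{The model and the precise results}

Fix $N\ge2$ and a logconcave probability density $\rho$ on $\R$. Let $I$ be the interior of its support, and write $[N]=\{1,\dots,N\}$.

\paragraph{Equilibrium measure.} For $s$ with $s/N\in I$, let
\[
\Omega_s=\Big\{x\in I^N:\ \sum_i x_i=s\Big\}.
\]
Let $\pi=\pi_s$ be the probability measure on $\Omega_s$ whose density is proportional to $\prod_i\rho(x_i)$.

\paragraph{Exchange dynamics.} A \emph{block} is a set $B\subseteq[N]$ with $|B|\ge2$. The Markov kernel $P_B$ on $I^N$ keeps the coordinates outside $B$. It redraws those in $B$ from the density proportional to $\prod_{i\in B}\rho(x_i')$ on the hyperplane $\sum_{i\in B}x_i'=\sum_{i\in B}x_i$. Given rates $c_B\ge0$, not all zero, set
\[
\mathcal L=\sum_B c_B(P_B-\Id),\qquad P_t=e^{t\mathcal L}.
\]
In other words, each block is updated at the rings of an independent Poisson clock of rate $c_B$. We say that the rates \emph{form a graph} if $c_B=0$ whenever $|B|>2$.

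\paragraph{Spectral gap.} Each $P_B$ is a conditional expectation in $L^2(\pi)$, so the dynamics is reversible. Its spectral gap is
\[
\gap=\inf_f\frac{\sum_B c_B\,\E_\pi(f-P_Bf)^2}{\Var_\pi f},
\]
where $f$ ranges over the nonconstant elements of $L^2(\pi)$.

\paragraph{Random walk.} Consider a particle that jumps to a uniform site of $B$ whenever the clock of a block $B$ containing it rings. The spectral gap of this walk is
\begin{equation}\label{eq:lambda}
\lambda=\min\Big\{\sum_B c_B\sum_{i\in B}(\theta_i-\bar\theta_B)^2:\ \sum_i\theta_i=0,\ \sum_i\theta_i^2=1\Big\},
\qquad \bar\theta_B=\frac1{|B|}\sum_{i\in B}\theta_i .
\end{equation}

\paragraph{Mixing time.} For $x\in\Omega_s$ and $\epsilon\in(0,1)$, let
\[
\tmix(\epsilon,x)=\inf\{t\ge0:\ \tv(P_t(x,\cdot),\pi)\le\epsilon\},
\]
where $\tv$ is the total variation distance. Since $\Omega_s$ may be unbounded, we keep track of the size of the starting point through
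\[
R(x)=1+\frac{\max_i|x_i-m|}{\sigma},\qquad m=\frac sN,\qquad \sigma^2=\Var_\pi(x_1).
\]

We can now state the two results.

\begin{theorem}\label{thm:gap}
Let $k\ge2$ be the smallest size of a block with positive rate, and set
\[
\kappa=\frac{k(N+1)}{2(k+1)N}>\frac13 .
\]
Then for every logconcave density $\rho$ and every $s$ with $s/N\in I$,
\[
\kappa\lambda\le\gap\le\lambda .
\]
\end{theorem}

On the complete graph with rates $1/N$ we have $\lambda=1/2$, so $\gap\ge\frac{N+1}{6N}$. For the exponential law the exact value is $\frac{N+1}{3N}$~\cite{GF08,Cap08}. On the torus $(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$ and unit rates, the gap is within a factor $3$ of $1-\cos(2\pi/L)$, in every dimension $d$.

\begin{theorem}\label{thm:mix}
There is a universal constant $C$ such that the following holds. Suppose that the rates form a connected graph. Then for all $x\in\Omega_s$ and $\epsilon\in(0,1)$,
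\[
\tmix(\epsilon,x)\le\frac C\lambda\log\frac{NR(x)}{\epsilon}.
\]
If the weighted graph is also vertex-transitive, there is $x\in\Omega_s$ with $R(x)\le2$ such that
\[
\tmix(1/2,x)\ge\frac{\log N-C}{2\lambda}.
\]
\end{theorem}

Section~\ref{sec:main} explains the strategy and proves Theorem~\ref{thm:gap}.

\section{Preliminaries}

We collect here the standard facts that we use and define the comparison process.

\subsection{Logconcavity and correlation}

A density is logconcave if it equals $e^{-V}$ for a convex function $V$ with values in $(-\infty,\infty]$. The measures $\pi$ and $P_B(x,\cdot)$ are logconcave on their affine hulls, and so have finite moments of all orders. Further one-dimensional facts are listed in Appendix~\ref{app:logconcave}. We also use Chebyshev's correlation inequality: two nondecreasing square-integrable functions of one real random variable have nonnegative covariance.

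\subsection{Decay rates and the spectral gap}

\begin{lemma}\label{lem:spectral}
Let $a\ge0$. Suppose that for every $f$ in a dense subset of $L^2(\pi)$ there is $C_f<\infty$ with $\Var_\pi(P_tf)\le C_fe^{-2at}$ for all $t\ge0$. Then $\gap\ge a$.
\end{lemma}

\begin{proof}
By the spectral theorem, $t\mapsto\Var_\pi(P_tf)$ is logconvex. Hence, for $0<t<T$,
\[
\Var_\pi(P_tf)\le(\Var_\pi f)^{1-t/T}\big(C_fe^{-2aT}\big)^{t/T}.
\]
Letting $T\to\infty$ gives $\Var_\pi(P_tf)\le e^{-2at}\Var_\pi f$. This extends to all of $L^2(\pi)$ by density, and we differentiate at $t=0$.
\end{proof}

\subsection{The linear exchange process}\label{sub:linear}

For a block $B$, let $(\beta_i)_{i\in B}$ be uniform on the simplex $\{\beta_i\ge0,\ \sum_{i\in B}\beta_i=1\}$. Define a random $N\times N$ matrix $M_B$ by
\[
(M_B\eta)_i=\beta_i\sum_{j\in B}\eta_j\quad(i\in B),\qquad (M_B\eta)_i=\eta_i\quad(i\notin B).
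\]
If $B_1,\dots,B_\ell$ are the blocks that ring up to time $t$, in this order, set
\[
M_t=M_{B_\ell}\cdots M_{B_1},
\]
with a fresh $\beta$ in each factor. These matrices have nonnegative entries and their columns sum to $1$. So they preserve the sum of the coordinates and do not increase the $\ell_1$ norm.

For a vector $\eta$ with positive entries, $M_t\eta$ is the exchange dynamics for the exponential law. In particular, each $M_B$ preserves the law of a vector of independent standard exponential variables, and also the uniform law on the simplex. We will apply $M_t$ to vectors with entries of both signs.

\subsection{Further notation}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. The indicator vector of $B$ is $\one_B$, and $\one=\one_{[N]}$. The orthogonal projection onto $\one^\perp$ is $\Pi$. We let $A_B=\E M_B$. This is the orthogonal projection that replaces $\theta_i$ by $\bar\theta_B$ for each $i\in B$. By Eq.~\eqref{eq:lambda}, $\lambda$ is the least eigenvalue on $\one^\perp$ of
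\[
\Delta=\sum_Bc_B(\Id-A_B).
\]

\section{Proof of the spectral gap bound}\label{sec:main}

By Lemma~\ref{lem:spectral}, it suffices to show that $P_tf$ flattens at rate $\kappa\lambda$ when $f$ is Lipschitz. We cannot expect a collision to bring two configurations closer in the Euclidean norm. Already for the exponential law, a difference $(1,1)$ on an edge is turned into one with expected squared norm $8/3$. So we follow all convex functions of the difference at once, using the next definition.

\begin{definition}\label{def:dom}
Let $M$ be a random matrix with nonnegative entries whose columns sum to $1$. A Markov kernel $P$ on $I^N$ is \emph{dominated} by $M$ if the following holds. Whenever $f:I^N\to\R$ is bounded and Lipschitz, $\Phi:\R^N\to\R$ is convex, and
\[
f(x)-f(y)\le\Phi(x-y)\qquad\text{for all }x,y\in I^N,
\]
we have
\[
Pf(x)-Pf(y)\le\E\,\Phi\big(M(x-y)\big)\qquad\text{for all }x,y\in I^N .
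\]
\end{definition}

The proof has two steps.
\begin{enumerate}
\item Show that the exchange dynamics is dominated by the linear process. This step uses logconcavity and is independent of the geometry.
\item Bound the decay of the linear process in terms of $\lambda$. This step does not involve $\rho$.
\end{enumerate}
They are carried out in the following two lemmas.

\begin{lemma}\label{lem:dom}
For every logconcave $\rho$, all rates $(c_B)$ and all $t\ge0$, the kernel $P_t$ is dominated by $M_t$.
\end{lemma}

\begin{lemma}\label{lem:decay}
With $\kappa$ as in Theorem~\ref{thm:gap}, we have $\E\|M_t\Pi\|_{\HS}^2\le(N-1)e^{-2\kappa\lambda t}$ for all $t\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $f$ be a bounded $L$-Lipschitz function on $I^N$, and let $x,y\in\Omega_s$. Then $x-y=\Pi(x-y)$. Lemma~\ref{lem:dom} with $\Phi=L|\cdot|$, followed by Lemma~\ref{lem:decay}, gives
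\[
|P_tf(x)-P_tf(y)|\le L\,\E|M_t\Pi(x-y)|\le L\sqrt N\,e^{-\kappa\lambda t}\,|x-y| .
\]
We square this and integrate over independent $x,y\sim\pi$, to obtain
\[
\Var_\pi(P_tf)\le L^2N^2\sigma^2e^{-2\kappa\lambda t}.
\]
The restrictions of such functions $f$ to $\Omega_s$ are dense in $L^2(\pi)$. Lemma~\ref{lem:spectral} therefore gives $\gap\ge\kappa\lambda$.

For the upper bound, take a unit vector $\phi\perp\one$ with $\Delta\phi=\lambda\phi$, and let $F(x)=\langle\phi,x\rangle$. The coordinates in $B$ are exchangeable under $P_B(x,\cdot)$, so the mean of this measure is $A_Bx$. Hence
\begin{equation}\label{eq:eigen}
\mathcal LF=-\lambda F .
\end{equation}
Since $F$ is a nonconstant element of $L^2(\pi)$, we conclude that $\gap\le\lambda$.
\end{proof}

\paragraph{Plan of the remaining sections.}
Section~\ref{sec:dom} proves Lemma~\ref{lem:dom}, first for pairs and then for larger blocks. Section~\ref{sec:decay} proves Lemma~\ref{lem:decay}. Section~\ref{sec:mix} uses the coupling from Section~\ref{sec:dom} to prove Theorem~\ref{thm:mix}.

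\section{Convex comparison with the linear process}\label{sec:dom}

This section proves Lemma~\ref{lem:dom}. The main point is to control how the outcome of one collision depends on the sum of the two colliding variables.

\subsection{A sharp form of Efron's theorem}

For $a$ with $a/2\in I$, let $q_a$ be the probability density on $\R$ given by
\[
q_a(z)\propto\rho(a/2+z)\,\rho(a/2-z).
\]
It is even and logconcave. Let $T_a:(0,1)\to\R$ be its quantile function, so that $T_a(1-u)=-T_a(u)$. With $U$ uniform on $(0,1)$, the update $P_{\{i,j\}}$ can be written as
\begin{equation}\label{eq:update}
x_i'=\frac a2+T_a(U),\qquad x_j'=\frac a2-T_a(U),\qquad a=x_i+x_j .
\end{equation}
Efron's theorem~\cite{Efr65} says that both $x_i'$ and $x_j'$ are nondecreasing in $a$. Equivalently, $a\mapsto T_a(u)$ is $\frac12$-Lipschitz. We improve the constant at every $u$.

\begin{lemma}\label{lem:quantile}
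For all $a,b$ with $a/2,b/2\in I$ and all $u\in(0,1)$,
\[
|T_a(u)-T_b(u)|\le\big|u-\tfrac12\big|\,|a-b| .
\]
\end{lemma}

For the exponential law, $T_a(u)=(u-\frac12)a$, so equality holds throughout.

\begin{proof}
By symmetry we may assume $u>1/2$. Suppose first that $\rho=e^{-V}$, where $V$ is smooth on $\R$ and $V''$ lies between two positive constants. Then $q_a$ is positive, has Gaussian tails and depends smoothly on $a$, which justifies the differentiations below. Fix $a$, write $q=q_a$, and define
\[
g(z)=\frac{V'(a/2+z)+V'(a/2-z)}{2},\qquad h(z)=\frac{V'(a/2+z)-V'(a/2-z)}{2}.
\]
Then
\[
\partial_zq=-2hq,\qquad \partial_aq=-(g-\bar g)q,\qquad\text{where }\bar g=\int_\R gq .
\]

Let $\E_+$ and $\Cov_+$ refer to the probability density $2q$ on $(0,\infty)$. Since $g$ and $q$ are even, $\bar g=\E_+g$. Put $z_0=T_a(u)>0$, and let $\chi$ be the indicator function of $(z_0,\infty)$. Differentiating the identity $\int_{T_a(u)}^\infty q_a=1-u$ in $a$ gives
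\begin{equation}\label{eq:velocity}
q(z_0)\,\partial_aT_a(u)=-\int_{z_0}^\infty(g-\bar g)q=-\frac12\Cov_+(g,\chi).
\end{equation}
The functions $h+g=V'(a/2+z)$ and $h-g=-V'(a/2-z)$ are both nondecreasing in $z$, as is $\chi$. Chebyshev's correlation inequality therefore gives
\[
|\Cov_+(g,\chi)|\le\Cov_+(h,\chi).
\]
The right-hand side can be computed. From $2hq=-\partial_zq$ we get $\E_+[h\chi]=q(z_0)$ and $\E_+h=q(0)$. Also $\E_+\chi=2(1-u)$. An even logconcave density is largest at $0$, so
\[
\Cov_+(h,\chi)=q(z_0)-2(1-u)\,q(0)\le(2u-1)\,q(z_0).
\]
Together with Eq.~\eqref{eq:velocity}, this gives $|\partial_aT_a(u)|\le u-\frac12$, as required.

For a general $\rho$, let $\gamma_\varepsilon$ be the centered Gaussian density of variance $\varepsilon$, and put
\[
\rho_\varepsilon(x)=(\rho*\gamma_\varepsilon)(x)\,e^{-\varepsilon x^2/2}.
\]
The function $-\log\rho_\varepsilon$ is smooth, with second derivative in $[\varepsilon,\varepsilon+1/\varepsilon]$. So the lemma holds for $\rho_\varepsilon$, whose normalization plays no role. Since $\rho$ is bounded and integrable, $\rho_\varepsilon\to\rho$ in $L^2(\R)$ as $\varepsilon\to0$. By the Cauchy--Schwarz inequality, the corresponding densities $q_a^\varepsilon$ converge to $q_a$ in $L^1(\R)$ whenever $a/2\in I$. The support of $q_a$ is an interval, so the quantiles converge at every $u\in(0,1)$. The inequality passes to the limit.
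\end{proof}

\subsection{Comparison for one collision}

The \emph{quantile coupling} updates two configurations at the same pair $\{i,j\}$ by Eq.~\eqref{eq:update}, using the same $U$. The two configurations need not have the same total sum.

\begin{lemma}\label{lem:pair}
Let $x,y\in I^N$, and let $(X,Y)$ be the result of one step of the quantile coupling at $\{i,j\}$. Then
\begin{enumerate}
\item[(i)] $|X_i-Y_i|+|X_j-Y_j|\le|x_i-y_i|+|x_j-y_j|$;
\item[(ii)] $\E\,\Phi(X-Y)\le\E\,\Phi\big(M_{\{i,j\}}(x-y)\big)$ for every convex $\Phi:\R^N\to\R$.
\end{enumerate}
In particular, $P_{\{i,j\}}$ is dominated by $M_{\{i,j\}}$.
\end{lemma}

\begin{proof}
Let $a=x_i+x_j$, $b=y_i+y_j$ and $r(u)=T_a(u)-T_b(u)$. Put $w=A_{\{i,j\}}(x-y)$, and let $e_1,\dots,e_N$ be the standard basis. Then
\[
X-Y=w+r(U)(e_i-e_j),
\]
while $M_{\{i,j\}}(x-y)$ has the law of
\[
w+(U-\tfrac12)(a-b)(e_i-e_j).
\]
By Lemma~\ref{lem:quantile}, $|r(u)|\le|u-\frac12||a-b|$. So the two numbers $\frac{a-b}2\pm r(U)$ do not have opposite signs, and their absolute values add up to $|a-b|$. This proves (i).

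For (ii), let
\[
H(z)=\tfrac12\Phi\big(w+z(e_i-e_j)\big)+\tfrac12\Phi\big(w-z(e_i-e_j)\big).
\]
This function is even and convex, so it is nondecreasing in $|z|$. Both $r(u)$ and $u-\frac12$ change sign under $u\mapsto1-u$. Therefore
\[
\E\,\Phi(X-Y)=\E\,H(r(U))\le\E\,H\big((U-\tfrac12)(a-b)\big)=\E\,\Phi\big(M_{\{i,j\}}(x-y)\big).
\]
The last assertion follows by taking expectations in $f(X)-f(Y)\le\Phi(X-Y)$.
\end{proof}

\subsection{Successive updates and larger blocks}

\begin{lemma}\label{lem:compose}
Suppose that $P_B$ is dominated by $M_B$ for every block with $c_B>0$. Then $P_t$ is dominated by $M_t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $P$ and $Q$ be dominated by independent matrices $M$ and $M'$, and let $f,\Phi$ be as in Definition~\ref{def:dom}. The function $Qf$ is bounded. It is also Lipschitz, as one sees by applying the definition with a multiple of the $\ell_1$ norm. Moreover,
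\[
Qf(x)-Qf(y)\le\Psi(x-y),\qquad\text{where }\Psi(\eta)=\E\,\Phi(M'\eta).
\]
The function $\Psi$ is finite and convex. Applying the domination of $P$ to $Qf$ and $\Psi$ shows that $PQ$ is dominated by $M'M$.

By induction, $P_{B_1}\cdots P_{B_\ell}$ is dominated by $M_{B_\ell}\cdots M_{B_1}$. We average over the sequence of blocks that ring up to time $t$.
\end{proof}

Lemmas~\ref{lem:pair} and~\ref{lem:compose} prove Lemma~\ref{lem:dom} for graphs. A larger block is handled by running pair collisions inside it for a long time. The argument uses Lemma~\ref{lem:decay}, whose proof is independent of this section.

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
By Lemma~\ref{lem:compose}, it suffices to show that $P_B$ is dominated by $M_B$ for each block $B$. Give rate $1$ to each pair inside $B$ and rate $0$ to all other blocks. Let $Q_t$ be the resulting exchange semigroup and $G_t$ the resulting linear process. We already know that $Q_t$ is dominated by $G_t$. By Lemma~\ref{lem:decay} on the vertex set $B$, there are numbers $\omega_t\to0$ such that
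\begin{equation}\label{eq:inside}
\E|G_t\zeta|\le\omega_t|\zeta|\qquad\text{for all }\zeta\text{ supported on }B\text{ with }\sum_i\zeta_i=0 .
\end{equation}
Let $f,\Phi$ be as in Definition~\ref{def:dom}, let $x,y\in I^N$, and put $\eta=x-y$. We will let $t\to\infty$ in
\begin{equation}\label{eq:limit}
Q_tf(x)-Q_tf(y)\le\E\,\Phi(G_t\eta).
\end{equation}

For the left-hand side, let $X'\sim P_B(x,\cdot)$. This law is invariant under $Q_t$, so $\E\,Q_tf(X')=P_Bf(x)$. The vector $x-X'$ is supported on $B$ and has sum zero. If $L$ is the Lipschitz constant of $f$, domination and Eq.~\eqref{eq:inside} give
\[
|Q_tf(x)-P_Bf(x)|\le L\,\omega_t\,\E|x-X'|\longrightarrow0 .
\]
The same holds at $y$.

For the right-hand side, let $\eta'=M_B\eta$, with $M_B$ independent of $G_t$. The restriction of $\eta'$ to $B$ is a fixed multiple of a uniform point of the simplex. So $G_t\eta'$ has the law of $\eta'$. By Eq.~\eqref{eq:inside}, $\E|G_t\eta-G_t\eta'|\to0$. All these vectors lie in the $\ell_1$ ball of radius $\|\eta\|_1$, where $\Phi$ is Lipschitz. Hence $\E\,\Phi(G_t\eta)\to\E\,\Phi(M_B\eta)$.

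In the limit, Eq.~\eqref{eq:limit} becomes $P_Bf(x)-P_Bf(y)\le\E\,\Phi(M_B\eta)$.
\end{proof}

\section{Decay of the linear process}\label{sec:decay}

As in~\cite{KQS25}, we work with the transposed matrices, which act by averaging. We include the computation for blocks of any size.

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Fix $\theta\in\R^N$ and a block $B$ of size $b\ge k$. Let $v_B=\sum_{i\in B}(\theta_i-\bar\theta_B)^2$. The matrix $M_B^\top$ replaces each coordinate in $B$ by $\sum_{i\in B}\beta_i\theta_i$. That is,
\[
M_B^\top\theta=A_B\theta+\xi\,\one_B,\qquad \xi=\sum_{i\in B}\beta_i(\theta_i-\bar\theta_B).
\]
For the uniform law on the simplex, $\E\beta_i=1/b$ and $\E\beta_i\beta_j=(1+\delta_{ij})/(b(b+1))$. Hence $\E\xi=0$ and $\E\xi^2=v_B/(b(b+1))$. We also have
\[
|\Pi A_B\theta|^2=|\Pi\theta|^2-v_B,\qquad |\Pi\one_B|^2=b\Big(1-\frac bN\Big).
\]
Combining these identities,
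\[
\E|\Pi M_B^\top\theta|^2-|\Pi\theta|^2=-\Big(1-\frac{1-b/N}{b+1}\Big)v_B=-\frac{b(N+1)}{(b+1)N}\,v_B\le-2\kappa\,v_B .
\]

Let $(\theta_t)$ be the Markov process started at $\theta$ that applies an independent copy of $M_B^\top$ at rate $c_B$. It stays in a bounded set. By the last display and Eq.~\eqref{eq:lambda},
\[
\frac{d}{dt}\E|\Pi\theta_t|^2\le-2\kappa\lambda\,\E|\Pi\theta_t|^2 .
\]
Given their number, the factors of $M_t$ are independent and identically distributed. Reversing their order does not change the law of the product, so $M_t^\top\theta$ has the law of $\theta_t$. Therefore
\[
\E|\Pi M_t^\top\theta|^2\le e^{-2\kappa\lambda t}|\Pi\theta|^2 .
\]
Summing over $\theta=e_1,\dots,e_N$ proves the lemma.
\end{proof}

\section{Mixing time on graphs}\label{sec:mix}

In this section the rates form a connected graph, and we prove Theorem~\ref{thm:mix}. Let $(X_t,Y_t)$ be two copies of the dynamics with the same clocks, updated by the quantile coupling. We apply Lemma~\ref{lem:pair}(ii) to the last update, then to the one before it, and so on. This is allowed because $\eta\mapsto\E\,\Phi(M_B\eta)$ is again convex. The result is
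\begin{equation}\label{eq:cx}
\E\,\Phi(X_t-Y_t)\le\E\,\Phi\big(M_t(X_0-Y_0)\big)
\end{equation}
for every nonnegative convex $\Phi$, where $M_t$ is independent of $(X_0,Y_0)$. The same inequality holds along any fixed sequence of edges.

\subsection{Merging two nearby configurations}

The quantile coupling brings two copies close to each other. To make them equal, we adapt the coupling of Smith~\cite{Smi13,Smi14}, which looks ahead at the sequence of edges.

\begin{lemma}\label{lem:merge}
Let $0<\delta\le\sigma$. Let $(X,Y)$ be a random pair in $\Omega_s\times\Omega_s$ with $Y\sim\pi$. Fix a sequence of edges $B_1,\dots,B_n$ that connects $[N]$. The updates of $X$ and $Y$ along this sequence can be coupled so that the final configurations differ with probability at most
\[
\Prob(\|X-Y\|_1>\delta)+11N(\delta/\sigma)^{1/3}.
\]
\end{lemma}

\begin{proof}
For $0\le\ell\le n$, let $\mathcal C_\ell$ be the partition of $[N]$ into the connected components of the graph with edges $B_{\ell+1},\dots,B_n$. Then $\mathcal C_0$ has one class, and $\mathcal C_n$ consists of singletons. Call step $\ell$ \emph{splitting} if $\mathcal C_\ell\ne\mathcal C_{\ell-1}$. There are exactly $N-1$ splitting steps.

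Write $\eta$ for the current difference of the two configurations, and $\eta^\pm$ for its positive and negative parts. After step $\ell$ we aim to have
\begin{equation}\label{eq:invariant}
\sum_{v\in A}\eta_v^+=\sum_{v\in A}\eta_v^-\le\frac\delta2\qquad\text{for every }A\in\mathcal C_\ell .
\end{equation}
For $\ell=0$ this is the event $\|X-Y\|_1\le\delta$. For $\ell=n$ it says that $\eta=0$. If it fails at some stage, we use the quantile coupling from then on.

\paragraph{Step 1: the coupling.} At a step that is not splitting, both endpoints of the edge lie in one class. We use the quantile coupling, which preserves Eq.~\eqref{eq:invariant} by Lemma~\ref{lem:pair}(i).

At a splitting step with edge $\{i,j\}$, one class of $\mathcal C_{\ell-1}$ splits into $A\ni i$ and $A'\ni j$. Put
\[
d=-\sum_{v\in A\setminus\{i\}}\eta_v .
\]
We couple the new values $X_i'$ and $Y_i'$ so as to maximize the probability that $X_i'=Y_i'+d$. The values at $j$ are then fixed by conservation. If this equality holds, the new difference sums to zero on $A$, and hence also on $A'$. Its positive part on $A$ has total mass
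\[
\max\Big\{\sum_{v\in A\setminus\{i\}}\eta_v^+,\ \sum_{v\in A\setminus\{i\}}\eta_v^-\Big\}\le\frac\delta2,
\]
and the same holds on $A'$. So Eq.~\eqref{eq:invariant} is preserved.

Given the joint past, each copy is always updated with the correct kernel. In particular, the second copy has law $\pi$ after every step.

\paragraph{Step 2: the probability of failure.} Consider a splitting step before which Eq.~\eqref{eq:invariant} holds. Let $a$ and $b$ be the sums over $\{i,j\}$ in the first and second copy. Then $|a-b|\le\delta/2$ and $|d|\le\delta/2$. Let $\tau(b)$ be the standard deviation of $q_b$, and set $r=\sigma^{2/3}\delta^{1/3}\ge\delta$.

Suppose that $\tau(b)\ge r$. By Lemma~\ref{lem:quantile}, $\tau(a)\ge r-\delta/4\ge r/2$. By Lemma~\ref{lem:facts}, the conditional densities of $X_i'$ and $Y_i'+d$ are then bounded by $2/r$. Under the quantile coupling, these two variables differ by at most $|a-b|+|d|\le\delta$. By Lemma~\ref{lem:tv}, the step fails with conditional probability at most
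\[
2\sqrt{2\delta/r}\le3(\delta/\sigma)^{1/3}.
\]

It remains to bound the probability that $\tau(b)<r$. Under $\pi$, the variable $D=(Y_i-Y_j)/2$ has conditional density $q_b$ given $Y_i+Y_j=b$. It is logconcave. By exchangeability and conservation, $\Cov_\pi(Y_i,Y_j)=-\sigma^2/(N-1)$, so $\Var D\ge\sigma^2/2$. The density of $D$ is therefore at most $\sqrt2/\sigma$. When $\tau(b)<r$, the event $|D|\le2r$ has conditional probability at least $3/4$. Hence
\[
\Prob(\tau(b)<r)\le\frac43\,\Prob(|D|\le2r)\le\frac{16\sqrt2}{3}\cdot\frac r\sigma\le8(\delta/\sigma)^{1/3}.
\]
A union bound over the splitting steps completes the proof.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:mix}]
Take $X_0=x$ and $Y_0\sim\pi$, and run the quantile coupling for a time $t_1$. Since $\E|x-Y_0|\le\sqrt N\sigma R(x)$ and $\kappa>1/3$, Eq.~\eqref{eq:cx} and Lemma~\ref{lem:decay} give
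\[
\E\|X_{t_1}-Y_{t_1}\|_1\le N^{3/2}\sigma R(x)\,e^{-\lambda t_1/3}.
\]

Next, reveal the edges that ring during a further time $t_2$. We first bound the probability that they fail to connect $[N]$, using the linear process $M_{t_2}$ built from these edges. If $A\ne[N]$ is a connected component, then $M_{t_2}^\top\one_A=\one_A$ and $M_{t_2}^\top\one=\one$. So $\Pi M_{t_2}^\top$ fixes the nonzero vector $\Pi\one_A$, and $\|M_{t_2}\Pi\|_{\HS}\ge1$. By Lemma~\ref{lem:decay}, this has probability at most $Ne^{-2\lambda t_2/3}$.

When the edges connect $[N]$, we apply Lemma~\ref{lem:merge}. This is legitimate because they are independent of $(X_{t_1},Y_{t_1})$. By Markov's inequality, for every $0<\delta\le\sigma$,
\[
\tv\big(P_{t_1+t_2}(x,\cdot),\pi\big)\le\frac{N^{3/2}\sigma R(x)}{\delta}\,e^{-\lambda t_1/3}+Ne^{-2\lambda t_2/3}+11N\Big(\frac\delta\sigma\Big)^{1/3}.
\]
Choose $\delta=\sigma(\epsilon/(33N))^3$, so that the last term equals $\epsilon/3$. The other two terms are at most $\epsilon/3$ once $t_1$ and $t_2$ are a large enough universal multiple of $\lambda^{-1}\log(NR(x)/\epsilon)$.
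\end{proof}

\subsection{The lower bound}

We use Wilson's method~\cite{Wil04}. The variance estimate that it needs comes from the convex comparison.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:mix}]
Let $G$ be a standard Gaussian vector in the $\lambda$-eigenspace of $\Delta$, and let $p$ be the dimension of this space. By transitivity, each coordinate of $G$ has variance $p/N$. So $\E\|G\|_1\ge\frac34\sqrt{pN}$, while $\E|G|\le\sqrt p$. Hence there is a unit eigenvector $\phi\perp\one$ with $\|\phi\|_1\ge\frac34\sqrt N$. Set
\[
x=m\one+\frac\sigma8\,\Pi\sgn(\phi).
\]
Then $|x_i-m|\le\sigma/4$ for all $i$. Lemma~\ref{lem:facts}, applied to a coordinate of $\pi$, shows that $x\in\Omega_s$. Let $X_0=x$ and $F=\langle\phi,\cdot\rangle$. By Eq.~\eqref{eq:eigen},
\begin{equation}\label{eq:mean}
\E F(X_t)=e^{-\lambda t}\,\frac\sigma8\,\|\phi\|_1\ge\frac{\sigma\sqrt N}{11}\,e^{-\lambda t}.
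\end{equation}

We next bound the second moments of the coordinates. Fix any finite sequence of edges, and let $M$ be the corresponding product of random matrices. Let $(X,Y)$ be the result of the quantile coupling along this sequence, started from $x$ and $Y_0\sim\pi$. Each coordinate of $x-Y_0$ has second moment at most $2\sigma^2$. Eq.~\eqref{eq:cx} and Minkowski's inequality, applied conditionally on $M$, give
\[
\E(X_i-Y_i)^2\le2\sigma^2\,\E(M\one)_i^2 .
\]
Let $Z$ be a vector of independent standard exponential variables, independent of $M$. Then $M\one=\E[MZ\mid M]$, and $MZ$ has the law of $Z$. By Jensen's inequality, $\E(M\one)_i^2\le2$. Since $Y\sim\pi$, we conclude that
\begin{equation}\label{eq:second}
\E(X_i-m)^2\le9\sigma^2\qquad\text{after any fixed sequence of updates.}
\end{equation}

An update at $\{i,j\}$ changes $F$ by $\phi_i-\phi_j$ times the change in the coordinate $i$. By Eq.~\eqref{eq:second}, the latter has second moment at most $36\sigma^2$. Also $\sum_{i<j}c_{\{i,j\}}(\phi_i-\phi_j)^2=2\lambda$. Together with Eq.~\eqref{eq:eigen}, this yields
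\[
\frac d{dt}\Var F(X_t)\le-2\lambda\Var F(X_t)+72\lambda\sigma^2,
\]
and so $\Var F(X_t)\le36\sigma^2$ for all $t$. Under $\pi$, the function $F$ has mean $0$ and variance $\sigma^2N/(N-1)\le2\sigma^2$. We apply Chebyshev's inequality to the event that $F$ exceeds half of the right-hand side of Eq.~\eqref{eq:mean}. This gives
\[
\tv\big(P_t(x,\cdot),\pi\big)\ge1-\frac{4\cdot38\cdot121}{N}\,e^{2\lambda t}.
\]
The right-hand side exceeds $1/2$ whenever $2\lambda t\le\log N-11$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL12} D.~Aldous and D.~Lanoue. A lecture on the averaging process. \emph{Probability Surveys}, 9, 2012.

\bibitem{BM13} F.~Barthe and E.~Milman. Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems. \emph{Communications in Mathematical Physics}, 323, 2013.

\bibitem{BW09} F.~Barthe and P.~Wolff. Remarks on non-interacting conservative spin systems: the case of gamma distributions. \emph{Stochastic Processes and their Applications}, 119, 2009.

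\bibitem{BKL26} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{Cap03} P.~Caputo. Uniform Poincar\'e inequalities for unbounded conservative spin systems: the non-interacting case. \emph{Stochastic Processes and their Applications}, 106, 2003.

\bibitem{Cap08} P.~Caputo. On the spectral gap of the Kac walk and other binary collision models. \emph{ALEA}, 4, 2008.

\bibitem{CLL22} P.~Caputo, C.~Labb\'e and H.~Lacoin. Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. \emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques}, 58, 2022.

\bibitem{CLR10} P.~Caputo, T.~M.~Liggett and T.~Richthammer. Proof of Aldous' spectral gap conjecture. \emph{Journal of the American Mathematical Society}, 23, 2010.

\bibitem{CCL03} E.~A.~Carlen, M.~C.~Carvalho and M.~Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Mathematica}, 191, 2003.

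\bibitem{CW94} M.-F.~Chen and F.-Y.~Wang. Application of coupling method to the first eigenvalue on manifold. \emph{Science in China, Series A}, 37, 1994.

\bibitem{Efr65} B.~Efron. Increasing properties of P\'olya frequency functions. \emph{Annals of Mathematical Statistics}, 36, 1965.

\bibitem{GF08} G.~Giroux and R.~Ferland. Global spectral gap for Dirichlet-Kac random motions. \emph{Journal of Statistical Physics}, 132, 2008.

\bibitem{Jan01} E.~Janvresse. Spectral gap for Kac's model of Boltzmann equation. \emph{Annals of Probability}, 29, 2001.

\bibitem{Kac56} M.~Kac. Foundations of kinetic theory. In \emph{Proceedings of the Third Berkeley Symposium on Mathematical Statistics and Probability}, volume~3, 1956.

\bibitem{KLS95} R.~Kannan, L.~Lov\'asz and M.~Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete \& Computational Geometry}, 13, 1995.

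\bibitem{KQS25} S.~Kim, M.~Quattropani and F.~Sau. Spectral gap of the KMP and other stochastic exchange models on arbitrary graphs. Preprint, 2025.

\bibitem{KMP82} C.~Kipnis, C.~Marchioro and E.~Presutti. Heat flow in an exactly solvable model. \emph{Journal of Statistical Physics}, 27, 1982.

\bibitem{LV07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms}, 30, 2007.

\bibitem{Mas03} D.~K.~Maslen. The eigenvalues of Kac's master equation. \emph{Mathematische Zeitschrift}, 243, 2003.

\bibitem{Sas13} M.~Sasada. On the spectral gap of the Kac walk and other binary collision models on $d$-dimensional lattice. In \emph{Symmetries, Integrable Systems and Representations}, Springer, 2013.

\bibitem{Smi13} A.~Smith. Analysis of convergence rates of some Gibbs samplers on continuous state spaces. \emph{Stochastic Processes and their Applications}, 123, 2013.

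\bibitem{Smi14} A.~Smith. A Gibbs sampler on the $n$-simplex. \emph{Annals of Applied Probability}, 24, 2014.

\bibitem{Wil04} D.~B.~Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Annals of Applied Probability}, 14, 2004.

\end{thebibliography}

\appendix
\section{Facts about logconcave densities on the line}\label{app:logconcave}

Linear images and convolutions of logconcave measures are logconcave, and a logconcave density on $\R$ is bounded and unimodal (see~\cite{LV07}). Section~\ref{sec:mix} also uses the two statements below.

\begin{lemma}[Lemmas 5.4 and 5.5 in~\cite{LV07}]\label{lem:facts}
Let $p$ be a logconcave density on $\R$ with mean $m$ and standard deviation $\sigma$. Then $p\le1/\sigma$, and each of the half-lines $(-\infty,m]$ and $[m,\infty)$ has mass at least $1/e$. Consequently, the support of $p$ contains the interval $(m-\sigma/e,\,m+\sigma/e)$.
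\end{lemma}

\begin{lemma}\label{lem:tv}
Let $Z,Z'$ be real random variables whose densities $p,p'$ are unimodal and bounded by $K$. If $\E|Z-Z'|\le w$, then $\tv(p,p')\le2\sqrt{Kw}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the uniform density on $[0,\ell]$. The function $p$ has total variation at most $2K$, so $\|p-p(\cdot-a)\|_1\le2K|a|$. Averaging over $a\in[0,\ell]$ gives $\|p-p*\nu\|_1\le K\ell$, and the same holds for $p'$. Moreover,
\[
\|p*\nu-p'*\nu\|_1\le\E\|\nu(\cdot-Z)-\nu(\cdot-Z')\|_1\le2w/\ell .
\]
Hence $\tv(p,p')=\frac12\|p-p'\|_1\le K\ell+w/\ell$, and we optimize over $\ell>0$.
\end{proof}

\end{document}
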